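\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newcommand{\er}{\hfill$\Diamond$}

\title[Stable embeddings of convex toric domains]
{Convex toric domains stably embed into a ball only through ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

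\begin{document}

\begin{abstract}
For every four-dimensional convex toric domain $X$ and every $N\ge1$, we find
the optimal size of a ball $B$ such that $X\times\C^N$ embeds symplectically
into $B\times\C^N$. This was previously known for ellipsoids and polydisks. We
show that one can never do better than to enclose $X$ in an ellipsoid and then
either fold it or use one of the full fillings on the Fibonacci staircase. In
the second case the ball is also optimal in dimension four. The proof has three
parts: (i) an area constraint on the holomorphic disks bounded by a monotone
torus in the domain, (ii) a way to carry curve counts from closed monotone
manifolds to $\C P^2\times\C^N$ using hyperbolic twistor spaces, and (iii) a
Hodge theoretic study of Laurent polynomials with the periods of $\C P^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

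Let $\Omega\subset\R^2_{\ge0}$ be a compact convex set with nonempty interior
that contains, along with each point $u$, the rectangle $[0,u_1]\times[0,u_2]$.
The associated \emph{convex toric domain} is
\[
X_\Omega=\{z\in\C^2 : (\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}.
\]
Triangles give the ellipsoids $E(a,b)$ and the balls $B^4(\mu)=E(\mu,\mu)$,
while rectangles give the polydisks $P(a,b)=B^2(a)\times B^2(b)$. Writing $\se$
for a symplectic embedding, we put
\[
c_N(\Omega)=\inf\{\mu : X_\Omega\times\C^N\se B^4(\mu)\times\C^N\},
\qquad N\ge0.
\]

For ellipsoids this quantity is understood. McDuff and Schlenk \cite{MSc}
computed it when $N=0$. For $N\ge1$, sharp obstructions were found for special
ellipsoids by Hind and Kerman \cite{HK}, along the Fibonacci staircase by
Cristofaro-Gardiner and Hind \cite{CGH}, and along the ghost stairs by
Cristofaro-Gardiner, Hind and McDuff \cite{CGHM}. McDuff and Siegel \cite{MSi}
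then settled all ellipsoids, using scattering diagrams.

Much less is known for other shapes. In dimension four there are sharp results
for certain polydisks \cite{HL,Hu,CN}. The underlying methods from embedded
contact homology have recently been developed further in \cite{Co,MST}. In the
stabilized case, Siegel \cite{S} described algebraic obstructions for general
convex toric domains, working in a virtual framework for symplectic field
theory. He deduced that the value for $P(1,a)$, $a\ge1$, is $\min(1+a,3)$. To
our knowledge the following has remained open.

\begin{question}\label{q:main}
What is $c_N(\Omega)$ for an arbitrary convex toric domain, when $N\ge1$?
\end{question}

\subsection{The Fibonacci ellipsoids}

There are two known ways to put an ellipsoid efficiently into a stabilized ball.
The first is Hind's folding construction \cite{Hi}. Together with \cite{PV}, it
gives
\begin{equation}\label{eq:fold}
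E(a,b)\times\C^N\se B^4(\mu)\times\C^N
\quad\text{if } N\ge1 \text{ and } \mu>\frac{3ab}{a+b}.
\end{equation}
To describe the second, define $g_k$ for $k\in\Z$ by $g_0=g_1=1$ and
$g_{k+1}+g_{k-1}=3g_k$. This is the sequence $\dots,5,2,1,1,2,5,13,\dots$ of odd
index Fibonacci numbers, and it satisfies
\begin{equation}\label{eq:markov}
1+g_k^2+g_{k+1}^2=3g_kg_{k+1}.
\end{equation}
By \cite{MSc}, the \emph{Fibonacci ellipsoids} fill the ball:
\begin{equation}\label{eq:fill}
E\Bigl(\frac{g_k}{g_{k+1}},\frac{g_{k+1}}{g_k}\Bigr)\se B^4(\mu)
\quad\text{for all }\mu>1.
\end{equation}
Put $n_k=(g_{k+1}^2,g_k^2)$, so that $n_{-1}=(1,4)$, $n_0=(1,1)$, $n_1=(4,1)$
and $n_2=(25,4)$. Define
\[
f_k(\Omega)=\frac{1}{g_kg_{k+1}}\max_{u\in\Omega}\,n_k\cdot u,
\qquad
\delta(\Omega)=\max\{t:(t,t)\in\Omega\}.
\]
Thus $f_k(\Omega)$ is the factor by which the triangle of the $k$th Fibonacci
ellipsoid must be scaled in order to contain $\Omega$. Our main result answers
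Question~\ref{q:main}.

\begin{theorem}\label{thm:main}
For every convex toric domain $X_\Omega\subset\C^2$ and every $N\ge1$,
\[
c_N(\Omega)=\min\Bigl\{3\delta(\Omega),\ \inf_{k\in\Z}f_k(\Omega)\Bigr\}.
\]
\end{theorem}

The obstruction is already present when the extra factors of the domain are
fairly small. Below, $\C P^2(\mu)$ is the projective plane with lines of area
$\mu$.

\begin{theorem}\label{thm:obs}
Let $N\ge0$, $\mu<3\delta(\Omega)$ and $S>2\mu/3$. If
\[
X_\Omega\times B^2(S)^N\se\C P^2(\mu)\times\C^N,
\]
then $f_k(\Omega)\le\mu$ for some $k\in\Z$.
\end{theorem}

Since $c_1(\Omega)\le c_0(\Omega)\le\inf_kf_k(\Omega)$, we also obtain sharp
results in dimension four.

\begin{corollary}\label{cor:four}
If $\inf_kf_k(\Omega)\le3\delta(\Omega)$, then $c_0(\Omega)=\inf_kf_k(\Omega)$.
Otherwise $c_0(\Omega)\ge3\delta(\Omega)$.
\end{corollary}

We do not determine $c_0(\Omega)$ in the second case. Note that
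\eqref{eq:markov} gives
\begin{equation}\label{eq:fk}
f_k(\Omega)\ge\Bigl(3-\frac1{g_kg_{k+1}}\Bigr)\delta(\Omega),
\end{equation}
so only finitely many $k$ are relevant to any given $\mu<3\delta(\Omega)$.

\begin{example}
(i) Put $x_k=g_{k+1}/g_k$ and let $a\ge1$. For $E(1,a)$ we have
$\delta=a/(a+1)$ and $f_k=\max(x_k,a/x_k)$. For $P(1,a)$ we have $\delta=1$ and
$f_k=x_k+a/x_k$. Theorem~\ref{thm:main} therefore contains the formulas of
\cite{MSi} and \cite{S}. Its proof uses neither.

(ii) Let $\Omega=\{u\in\R^2_{\ge0}: u_1+\frac4{25}u_2\le1,\ u_2\le h\}$ with
$1\le h\le\frac{25}4$. This is $E(1,\frac{25}4)$ with its tip cut off. Here
$\delta=\frac{25}{29}$ and $f_{-1}\ge f_0$, while $f_k\ge\frac52$ for $|k|\ge2$
by \eqref{eq:fk}. Hence
\[
c_N(\Omega)=\min\Bigl\{1+\frac{21h}{25},\ 2+\frac{9h}{50},\ \frac52\Bigr\}
\quad\text{for all }N\ge0.
\]
Each of the three terms is the smallest for an interval of values of $h$.

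(iii) The constant $2/3$ in Theorem~\ref{thm:obs} cannot be lowered. Given
$0<\lambda<2/3$, choose $\mu<3$ with $1+\lambda\mu<\mu$. Then
$P(1,a)\times B^2(\lambda\mu)$ embeds into $B^4(\mu)\times\C$ by permuting the
factors, although $f_k\ge2\sqrt a>\mu$ for all $k$ when $a\ge3$. \er
\end{example}

\subsection{Methods and relationship with the ghost stairs}

Our strategy resembles that of \cite{CGHM}. That paper relies on the fact that a
genus zero curve with one end on the domain keeps its index under
stabilization. It produces such curves by a counting argument. The neck is
stretched on a class with $12$ representatives, and the unwanted breakings are
shown to account for at most $9$ of them.

We too compare a known count of closed curves with the ways in which they can
break, but there are two differences. First, we break the curves around a Lagrangian
torus $L$ inside the domain. If $\mu<3\delta(\Omega)$, then $L$ can be chosen to
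be monotone. The curves with one end are now disks of Maslov index two with
boundary on $L$, and their numbers are the coefficients of a Laurent polynomial
$W_L$. Each disk confines $\Omega$ to a half plane.

Second, we use all degrees at once. Building on a neck stretching argument of
Cieliebak and Mohnke \cite{CM}, Tonkonog \cite{T} showed that the constant terms
of the powers of $W_L$ count closed curves. This is the one deep symplectic
input to our obstruction. It is stated for closed monotone manifolds, and in
\S\ref{ss:stab} we transfer it to $\C P^2\times\C^N$.

It then remains to show that the closed counts cannot be reached unless the
disks confine $\Omega$ to one of the Fibonacci triangles. This is a statement
about Laurent polynomials, and it is proved in \S\ref{sec:newton}. Tonkonog
conjectured in \cite{T} that every Laurent polynomial in two variables with the
right constant terms is the potential of one of Vianna's tori \cite{V}. This
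needs further hypotheses, as Example~\ref{ex:cover} shows. We prove a
containment of Newton polygons, which is enough for our purposes.

\section{Preliminaries}

\subsection{Laurent polynomials and their periods}

The $d$th \emph{period} $\phi_d(W)$ of a complex Laurent polynomial $W$ is the
constant term of $W^d$. Periods do not change when the variables are rescaled,
and they have two further elementary properties.
\begin{itemize}
\item[(P1)] Suppose a linear functional is nonnegative on all exponents of $W$.
Deleting the monomials on which it is positive does not change the periods.
\item[(P2)] The series $\sum_d\phi_d(W)t^d/d!$ is multiplicative under sums of
polynomials in disjoint sets of variables.
\end{itemize}
For $W\in\C[x^{\pm1},y^{\pm1}]$, let $\Delta(W)$ be the convex hull of its
exponents, and put
\[
\Pi(W)=\{u\in\R^2 : 1+m\cdot(u-(1,1))\ge0\text{ for all }m\in\Delta(W)\}.
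\]
Our model is
\[
W_0=x+y+\frac1{xy}.
\]
Its nonzero periods are $\phi_{3d}(W_0)=(3d)!/(d!)^3$. The polygon $\Pi(W_0)$
has vertices $(0,0),(3,0),(0,3)$, and so has area $9/2$.

\begin{definition}
A Laurent polynomial is of \emph{corner type} if it has the form
\[
W=ax+by+\sum w_{ij}\,x^{-i}y^{-j},
\]
where the sum is over $i,j\ge0$ with $i+j\equiv2\pmod3$. It is
\emph{normalized} if $a=b=1$ and $0$ lies in the interior of $\Delta(W)$.
\end{definition}

\subsection{Basics of disk potentials}

Let $X$ be either a closed symplectic manifold or
\[
M_N=\C P^2(3)\times\C^N.
\]
On $M_N$ we only use almost complex structures that are standard outside a
compact set, so that the maximum principle applies. We call a Lagrangian torus
$L\subset X$ \emph{monotone} if every class in $H_2(X,L)$ has area equal to half
its Maslov index. This forces $[\omega]=c_1(X)$ in $H^2(X;\R)$.

For a generic compatible $J$, finitely many $J$-holomorphic disks of Maslov
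index two have boundary on $L$ and pass through a generic point of $L$. The
\emph{potential} $W_L\in\Z[H_1(L)]$ is the signed sum of their boundary classes.
It does not depend on $J$. The signs depend on a spin structure, but changing it
only changes the signs of some variables, and so does not affect the periods.
We use the following standard facts; see \cite{CO} and \cite[\S1.1]{T}.
\begin{itemize}
\item The potential of a product of monotone tori is the sum of their
potentials. It is computed by a split almost complex structure.
\item The circle of area $1$ in $\C$, the equator in the sphere of area $2$, and
the Clifford torus in $\C P^2(3)$ have potentials $z$, $z+z^{-1}$ and $W_0$.
\end{itemize}

\begin{theorem}[{Tonkonog \cite[Theorem 1.1, Corollary 1.2]{T}}]\label{thm:T}
Let $X$ be a closed symplectic manifold and $L\subset X$ a monotone Lagrangian
torus. For $d\ge2$, the number $\phi_d(W_L)/d!$ is the genus zero descendant
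invariant $\langle\psi_{d-2}\,\mathrm{pt}\rangle$ of $X$ in Chern number $d$. In
particular, it does not depend on $L$.
\end{theorem}

In our applications $\phi_1(W_L)=0$, since there are no spherical classes of
Chern number one.

\section{Stabilizable disks}

\subsection{The setup}

The theorems follow from three propositions. The first says that each disk gives
an obstruction. It is a case of the bound on flux of Shelukhin, Tonkonog and
Vianna \cite{STV}. We give a direct proof in \S\ref{ss:area}.

\begin{proposition}\label{prop:flux}
Let $n=N+2$ and let $Q\subset\R^n$ be open and convex. Suppose that
$(\R/\Z)^n\times Q$, with the form $\sum du_i\wedge d\theta_i$, is
symplectically embedded in $M_N$, and that the torus $L$ over $u^0\in Q$ is
monotone. If $v\in\Z^n$ is an exponent of $W_L$, then
\[
1+v\cdot(u-u^0)>0\quad\text{for all }u\in Q.
\]
\end{proposition}

The second, proved in \S\ref{ss:stab}, says that the closed counts survive
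stabilization.

\begin{proposition}\label{prop:period}
If $L\subset M_N$ is a monotone Lagrangian torus, then $W_L$ has the same
periods as $W_0$.
\end{proposition}

The third says that these counts force the disks that we need. Its proof takes
up \S\ref{sec:newton}.

\begin{proposition}\label{prop:newton}
If $W$ is of corner type and has the same periods as $W_0$, then
$-n_k\in\Delta(W)$ for some $k\in\Z$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Rescale so that $\mu=3$. Then $\delta=\delta(\Omega)>1$ and $S>2$. Let
$L\subset M_N$ be the image of the product torus whose circles all have area
$1$. The group $H_2(M_N,L)$ is generated by the line and the images of the
coordinate disks, so $L$ is monotone. We use the boundaries of these disks as a
basis of $H_1(L)$, and call the corresponding variables $x,y,z_1,\dots,z_N$. By
Proposition~\ref{prop:flux}, every exponent $v$ of $W_L$ satisfies
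\begin{equation}\label{eq:half}
1+v\cdot(u-(1,\dots,1))\ge0\quad\text{for all }u\in\Omega\times[0,S]^N.
\end{equation}

\step{Step 1.} \emph{Removing the extra variables.}

Take all coordinates of $u$ equal to $1$, except for an $S$ in the place
corresponding to $z_j$. Then \eqref{eq:half} shows that the exponent of $z_j$ is
at least $-1/(S-1)>-1$, and hence is nonnegative. Let $W(x,y)$ be the result of
setting every $z_j=0$ in $W_L$. By (P1) and Proposition~\ref{prop:period}, $W$
has the same periods as $W_0$. By \eqref{eq:half}, $\Omega\subset\Pi(W)$.

\step{Step 2.} \emph{$W$ is of corner type.}

Let $m=(m_1,m_2)$ be an exponent of $W$. A disk with this boundary is homologous
to $m_1$ times the first coordinate disk, plus $m_2$ times the second, plus $d$
lines for some $d\in\Z$. Since its Maslov index is two, $m_1+m_2=1-3d$. Since
$(0,0)\in\Pi(W)$, we have $m_1+m_2\le1$. Since $(0,\delta)\in\Pi(W)$, we have
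\[
(\delta-1)m_2\ge m_1-1.
\]
So if $m_1\ge1$, then $m_2\ge0$ and therefore $m=(1,0)$. Likewise $m_2\ge1$
forces $m=(0,1)$. In all other cases $m=(-i,-j)$ with $i,j\ge0$ and
$i+j=3d-1$.

\step{Step 3.} \emph{Conclusion.}

By Proposition~\ref{prop:newton}, $-n_k\in\Delta(W)$ for some $k$. Every
$u\in\Omega\subset\Pi(W)$ then satisfies
\[
n_k\cdot u\le1+g_k^2+g_{k+1}^2=3g_kg_{k+1},
\]
which says that $f_k(\Omega)\le3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ball $B^4(\mu)$ embeds into $\C P^2(\mu')$ for each $\mu'>\mu$, so
Theorem~\ref{thm:obs} gives the lower bound. The inequality
$c_N(\Omega)\le f_k(\Omega)$ follows from \eqref{eq:fill}.

It remains to show that $c_N(\Omega)\le3\delta$, where $\delta=\delta(\Omega)$.
A supporting line of $\Omega$ at $(\delta,\delta)$ has the form
$pu_1+qu_2=\delta$ with $p,q\ge0$ and $p+q=1$. Given $\delta'>\delta$, we may
perturb $p$ and $q$ to be positive, keeping $p+q=1$, in such a way that
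$X_\Omega\subset E(\delta'/p,\delta'/q)$. Now \eqref{eq:fold} gives
$c_N(\Omega)\le3\delta'$.
\end{proof}

\subsection{The area constraint}\label{ss:area}

We use the device, often called Fukaya's trick, of choosing one almost complex
structure that is tamed by two symplectic forms.

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Fix a point of $Q$ other than $u^0$. Make a real affine change of the
coordinates $u_i$, and the dual change of the constant one-forms $d\theta_i$, so
that $u^0=0$ and the given point is $(\ell,0,\dots,0)$ with $\ell>0$. Write
$u=(u_1,u')$, and choose $\rho>0$ so that $Q$ contains the box
\[
K=[-\rho,\ell+\rho]\times\{|u'|\le\rho\}.
\]
Choose a function $g(u_1)$ supported in $(-\rho,\ell+\rho)$, with $g(0)=\ell$
and $1+g'>0$. Choose also $\chi(u')\in[0,1]$ supported in $\{|u'|<\rho\}$, with
$\chi(0)=1$. The map
\[
(\theta,u_1,u')\mapsto(\theta,\ u_1+\chi(u')g(u_1),\ u')
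\]
extends by the identity to a diffeomorphism $\sigma$ of $M_N$. The form
$\omega'=\sigma^*\omega$ agrees with $\omega$ except over $K$, where
\[
\omega'=(1+\chi g')\,du_1\wedge d\theta_1+g\,d\chi\wedge d\theta_1
+\sum_{i>1}du_i\wedge d\theta_i .
\]

Over $K$, define $J\partial_{u_1}=\varepsilon\partial_{\theta_1}$ and
$J\partial_{u_i}=\partial_{\theta_i}$ for $i>1$. Extend $J$ to an
$\omega$-compatible structure on $M_N$. Given a vector $\xi$ with
$u$-components $(a_1,a')$ and $\theta$-components $(b_1,b')$, put
$A=\sqrt\varepsilon\,a_1$ and $B=b_1/\sqrt\varepsilon$. Then
\[
\omega'(\xi,J\xi)=(1+\chi g')(A^2+B^2)+|a'|^2+|b'|^2
+\sqrt\varepsilon\,g\,\bigl(A\,d\chi(a')+B\,d\chi(b')\bigr).
\]
So $\omega'$ tames $J$ when $\varepsilon$ is small. This remains true after a
small generic perturbation of $J$.

Since $v$ is an exponent of $W_L$, there is a $J$-holomorphic disk of
$\omega$-area $1$ with boundary class $v$. Its $\omega'$-area is positive. On
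the other hand, $\sigma$ is the end of an isotopy that slides $L$ along the
segment from $u^0$ to the given point $u$. By Stokes' theorem the $\omega'$-area
is therefore $1+v\cdot(u-u^0)$.
\end{proof}

\subsection{The stabilization process}\label{ss:stab}

To apply Theorem~\ref{thm:T}, we must place a large piece of $M_N$ inside a
closed manifold with $[\omega]=c_1$. Compactifying $\C^N$ to a large torus or
projective space destroys this equality. We use instead the twistor spaces of
hyperbolic six-manifolds. Reznikov \cite{R} showed that these are symplectic,
and Fine and Panov \cite{FP} that they are monotone. What we need in addition is
that they contain large product regions.

\begin{lemma}\label{lem:twistor}
For every $R>0$ there is a closed symplectic $12$-manifold $Z$, with
$[\omega]=c_1(Z)$ in $H^2(Z;\R)$, that contains a symplectically embedded copy
of $S^2\times B^{10}(R)$. Here the sphere has area $2$.
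\end{lemma}

\begin{proof}
Let $G=SO_0(6,1)$, and identify its Lie algebra with the dual using
$\langle A,B\rangle=\operatorname{tr}(AB)$. Let $j_0\in\mathfrak{so}(6)$ be the
standard complex structure on $\R^6$. Its stabilizer in $G$ is $U(3)$. The orbit
$\mathcal O=\Ad(G)j_0$ has dimension $12$ and carries the Kirillov form
$\omega$.

\step{Step 1.} \emph{$\mathcal O$ contains $S^2\times B^{10}(R)$ for all $R$,
for a fixed area form on $S^2$.}

Consider the Iwasawa decomposition $G=VA\,SO(6)$, where $V\cong\R^5$ is abelian
and $A=\{a_t\}$ acts on the Lie algebra of $V$ by $e^t$. This Lie algebra
consists of elements $X_w$, $w\in\R^5$, whose component in $\mathfrak{so}(6)$ is
the infinitesimal rotation $w\wedge e_6$. Each point of $\mathcal O$ is uniquely
of the form $\Ad(va_t)j$, where $v\in V$ and $j$ is an orthogonal complex
structure on $\R^6$ inducing the standard orientation. We have
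\[
\langle\Ad(va_t)j,X_w\rangle=e^{-t}\langle j,X_w\rangle
=\pm2e^{-t}\,(je_6)\cdot w .
\]
Thus, up to a constant factor, the moment map for the free and proper action of
$V$ is $e^{-t}je_6\in\R^5$. One of its level sets is
\[
\Lambda=\{t=0,\ je_6=e_5\}\cong V\times S^2,
\]
where $S^2$ is the space of orthogonal complex structures on $\R^4$ inducing a
given orientation. So $\Lambda$ is coisotropic, and $\omega|_\Lambda$ is the
pullback of an area form on $S^2$.

Divide by the lattice $\Z^5\subset V$. By the coisotropic neighborhood theorem,
the compact submanifold $\Lambda/\Z^5$ has a neighborhood symplectomorphic to
$S^2\times(\R/\Z)^5\times B$ with the product form, where $B\subset\R^5$ is a
small ball. Lifting back, we find that $\mathcal O$ contains
$S^2\times(\R^5\times B)$. The subset $\R^5\times B$ of $T^*\R^5$ contains linear
symplectic images of arbitrarily large balls.

\step{Step 2.} \emph{Compact quotients.}

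By Borel \cite{B}, $G$ has a torsion free cocompact lattice $\Gamma$. It acts
freely and properly on $\mathcal O$, and $Z=\Gamma\backslash\mathcal O$ is a
closed symplectic manifold. Only finitely many elements of $\Gamma$ fail to
displace a given compact subset of $\mathcal O$. Since $\Gamma$ is a finitely
generated linear group, it is residually finite. So, after passing to a subgroup
of finite index, we may assume that the given compact set embeds in $Z$.

\step{Step 3.} \emph{Monotonicity.}

Since $U(3)$ is compact, $\mathcal O$ has an invariant compatible almost complex
structure. The line bundle $\det TZ$ is then associated to the principal bundle
$\Gamma\backslash G\to Z$ by a character of $U(3)$, that is, by a power of the
determinant. The orthogonal complement of $\mathfrak u(3)$ defines a connection
on this principal bundle. The induced curvature on $\det TZ$ is a constant
multiple of $(A,B)\mapsto\langle j_0,[A,B]\rangle$, which is the Kirillov form.
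Hence $c_1(Z)=\lambda[\omega]$ for a constant $\lambda$ independent of $\Gamma$.

The spheres of Step 1 are symplectic and have trivial normal bundle, so they
have Chern number $2$. Therefore $\lambda>0$. Replacing $\omega$ by
$\lambda\omega$ at the outset gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:period}]
Multiplying $L$ by a circle of area $1$ in a new factor $\C$ adds a new variable
to $W_L$. By (P1) this does not change the periods. So we may assume that
$N=5m$ with $m\ge1$. Let $L_0\subset M_N$ be the product of the Clifford torus
with $N$ such circles. Its potential has the periods of $W_0$.

Choose generic almost complex structures on $M_N$ computing $W_L$ and $W_{L_0}$.
Choose $\rho$ so that both tori lie over the open Euclidean ball
$B_\rho\subset\C^N$ of radius $\rho$, and both structures are standard away from
this ball. By Lemma~\ref{lem:twistor} there is a $Z$ such that the closed
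manifold $X=\C P^2(3)\times Z^m$ contains a neighborhood of the closure of
\[
\mathcal U=\C P^2(3)\times B_{\rho+2}\times(S^2)^m .
\]
Let $\widehat L\subset\mathcal U$ be the product of $L$ with the $m$ equators.
Because $\mathcal U$ is simply connected, each class in $H_2(X,\widehat L)$ is
the sum of a class in $H_2(X)$ and a class in $H_2(\mathcal U,\widehat L)$.
Hence $\widehat L$ is monotone in $X$.

Give $\mathcal U$ the split almost complex structure, and extend it compatibly
over $X$. We claim that every holomorphic disk of Maslov index two with boundary
on $\widehat L$ stays in $\mathcal U$. Otherwise it passes over a point
$z\in\C^N$ with $|z|=\rho+1$. The part of the disk over the open unit ball about
$z$ projects to a proper holomorphic curve through the center of that ball. By
the monotonicity inequality, this curve has area at least $\pi$. But the whole
disk has area $1$. This proves the claim, and so
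\[
W_{\widehat L}=W_L+\sum_{i=1}^m(t_i+t_i^{-1}),
\]
where the $t_i$ are new variables. The same formula holds for $L_0$. By
Theorem~\ref{thm:T}, $W_{\widehat L}$ and $W_{\widehat L_0}$ have the same
periods. Now use (P2) and cancel the common factor, which is a power series with
constant term $1$.
\end{proof}

\section{The Newton polygon}\label{sec:newton}

This section proves Proposition~\ref{prop:newton}. We show that the level curves
of $W$ map to those of $W_0$, and deduce that $\Pi(W)$ has area $9/(2r)$ for a
positive integer $r$. If $r=1$, the map is birational and $\Delta(W)$ is a
triangle with a vertex at some $-n_k$. If $r\ge2$, the polygon $\Pi(W)$ is so
small that an elementary argument applies.

\subsection{The pencil of level curves}

Let $W$ be a normalized polynomial of corner type, and put
\[
\Theta=\frac{dx\wedge dy}{xy}.
\]
Choose a smooth projective toric compactification $\overline Y$ of $(\C^*)^2$
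whose fan refines the normal fan of $\Delta(W)$. We also ask that it have a
boundary divisor $D_x$ on which $x=\infty$ and $y$ is a coordinate. Since $0$ is
interior to $\Delta(W)$, the function $W$ has a pole along each boundary
divisor. Near each torus fixed point it is a monomial times a unit. So its
points of indeterminacy are smooth points of the boundary. Resolving them gives
a surface $Y$ and a morphism $W\colon Y\to\C P^1$. Write $C_s$ for the fiber
over $s$, and $F=C_\infty$.

The form $\Theta$ has simple poles along the strict transform of the toric
boundary, which lies in $F$, and it has no other poles. Hence the equation
$\Theta=dW\wedge\alpha_s$ defines a holomorphic one-form $\alpha_s$ on each
smooth fiber with $s\ne\infty$.

In the coordinates $\xi=1/x$, $\eta=y/x$ we have
$W=\xi^{-1}(1+\eta+O(\xi^3))$. Blowing up $(\xi,\eta)=(0,-1)$ once therefore
produces a section of $Y\to\C P^1$. In particular, the fibers are connected.

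The complement of $(\C^*)^2$ in $Y$ is a normal crossing union of smooth
rational curves, and its dual graph has just one cycle, the toric boundary. The
fiber $F$ is a connected part of it that contains this cycle. For large $R$, the
open set $\mathcal N=\{|W|>R\}\subset Y$ retracts onto $F$. Thus
\begin{equation}\label{eq:H1}
H^1(\mathcal N;\Z)\cong\Z .
\end{equation}

\begin{lemma}\label{lem:gamma}
For large $|s|$, the set $\gamma=\{(x,y)\in C_s:|x|>1,\ |y|=1\}$ is an embedded
circle, and
\begin{equation}\label{eq:period}
\int_\gamma\alpha_s=2\pi i\sum_{d\ge0}\phi_d(W)\,s^{-d-1}.
\end{equation}
Moreover, a generator $\zeta$ of $H^1(\mathcal N;\Z)$ restricts to
$H_1(C_s;\Z)$ as $\beta\mapsto\beta\cdot\gamma$.
\end{lemma}

\begin{proof}
The only monomial of $W$ with a positive power of $x$ is $x$ itself. So for
$|y|=1$ and large $|s|$, Rouch\'e's theorem shows that $W(x,y)=s$ has exactly
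one solution with $|x|>1$, and that it is simple. Thus $\gamma$ is a circle,
which we orient by $y$. The series in \eqref{eq:period} equals
\[
\frac1{(2\pi i)^2}\int_{|x|=|y|=1}\frac{\Theta}{s-W}.
\]
Evaluate the integral over $x$ by residues in $|x|>1$. There is no residue at
infinity, and the simple root contributes $dy/(xy\,\partial_xW)=\alpha_s$. This
gives \eqref{eq:period}.

The set $\{1<|x|\le\infty,\ |y|=1\}\cap\mathcal N$ is a cooriented real
hypersurface that is closed in $\mathcal N$. It meets $C_s$ transversally in
$\gamma$. It meets $F$ only in the circle $|y|=1$ of $D_x$, which a loop around
the toric boundary crosses once. Its dual class is therefore the required
generator.
\end{proof}

All this applies to $W_0$, and we mark the resulting objects with a $0$. Here we
take the fan whose rays are given by the nine lattice points on the boundary of
the triangle polar to $\Delta(W_0)$. Then $W_0$ has a simple pole along each
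boundary divisor, and has three simple base points. So $Y_0$ is a rational
elliptic surface, and $F_0$ is a reduced cycle of nine rational curves.

\begin{lemma}\label{lem:model}
The monodromy orbit of $\gamma_0$ is infinite and spans $H_1(C^0_s;\Z)$. The
monodromy representation on $H_1(C^0_s;\C)$ is irreducible.
\end{lemma}

\begin{proof}
For real $s>3$, the oval $\nu=\{x,y>0,\ W_0=s\}$ is the vanishing cycle of the
nondegenerate critical point $(1,1)$, which is the only critical point over $3$.
It meets $\gamma_0$ just once, transversally, at the point where $y=1$ and
$x>1$. So $\nu$ and $\gamma_0$ form a basis of $H_1(C_s^0;\Z)$. The monodromy
around $s=3$ sends $\gamma_0$ to $\gamma_0\pm\nu$ and fixes $\nu$. This proves
the first statement, and shows that an invariant line must be $\C\nu$. The
monodromy around the cycle $F_0$ is a nontrivial unipotent map fixing
$\gamma_0$, so an invariant line must also be $\C\gamma_0$. Hence there is none.
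\end{proof}

\begin{lemma}\label{lem:interior}
If $W$ is of corner type and has the same periods as $W_0$, then $W$ is
normalized after rescaling $x$ and $y$.
\end{lemma}

\begin{proof}
Suppose that $0$ is not interior to $\Delta(W)$. By (P1), $W$ has the periods of
a Laurent polynomial $h(z)$ in one variable. Then
$\sum\phi_d(W)s^{-d-1}$ is a sum of residues of $dz/(z(s-h))$, and so is an
algebraic function of $s$. But by \eqref{eq:period} and Lemma~\ref{lem:model},
this series has infinitely many analytic continuations, because distinct classes
on an elliptic curve have distinct integrals. So $0$ is interior to
$\Delta(W)$. This forces the coefficients of $x$ and $y$ to be nonzero, and we
rescale them to be $1$.
\end{proof}

\subsection{The comparison map}

From now on, $W$ is normalized and has the same periods as $W_0$.

We use three results of Deligne \cite[4.2.6, 4.1.2, 4.4.3]{D} about smooth
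projective families over a smooth algebraic curve $U$.
\begin{itemize}
\item The monodromy representations on rational homology are semisimple.
\item The Hodge components of a monodromy invariant class are invariant, and
keep their type at every point of $U$. By the K\"unneth formula and duality,
this applies to equivariant maps between the homology groups of two families.
\item A morphism between the integral variations of Hodge structure $H_1$ of two
abelian schemes over $U$ is induced by a homomorphism of abelian schemes.
\end{itemize}

\begin{proposition}\label{prop:map}
There are positive integers $q,r$ and a dominant rational map
$\psi\colon Y\dashrightarrow Y_0$ such that
\[
W=W_0\circ\psi,\qquad\psi^*\Theta=qr\,\Theta,\qquad\deg\psi=q^2r .
\]
If $r=1$, then $q=1$.
\end{proposition}

\begin{proof}
Let $U\subset\C$ be a Zariski open set over which both families are smooth, and
fix $s\in U$ with $|s|$ large.

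\step{Step 1.} \emph{There is a $\pi_1(U)$-equivariant map
$p\colon H_1(C_s;\Q)\to H_1(C^0_s;\Q)$ with $p(\gamma)=\gamma_0$.}

By \eqref{eq:period} and analytic continuation,
\[
\int_{g\gamma}\alpha_s=\int_{g\gamma_0}\alpha^0_s
\quad\text{for all }g\in\Q[\pi_1(U)].
\]
If $g\gamma=0$, then the right side vanishes, and hence $g\gamma_0=0$ because
$C^0_s$ is elliptic. So $g\gamma\mapsto g\gamma_0$ is a well defined equivariant
map on the subrepresentation generated by $\gamma$. By semisimplicity it extends
to $H_1(C_s;\Q)$.

\step{Step 2.} \emph{Constructing $\psi$.}

The Hodge components of $p$ have types $(-1,1)$, $(0,0)$ and $(1,-1)$, and each
is equivariant. The image of the first or the last is an invariant subspace
contained in one of the two Hodge lines of $H_1(C^0_s;\C)$. By
Lemma~\ref{lem:model} it is zero. So $p$ is a morphism of variations of Hodge
structure.

Let $\kappa$ be the least positive integer such that $\kappa p$ is integral.
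Then $\kappa p$ is induced by a homomorphism from the relative Jacobian of $Y$
over $U$ to the elliptic curve $Y_0$ over $U$. Compose this with the
Abel--Jacobi map given by the section of $Y$. The result is a rational map
$\psi$ with $W=W_0\circ\psi$ that is a morphism over $U$ and induces $\kappa p$
on the homology of the fibers. It is dominant since $p\ne0$.

\step{Step 3.} \emph{$\psi^*\Theta=\kappa\Theta$.}

On $Y_0$ the form $\Theta$ is regular away from $F_0$ and has logarithmic poles
along $F_0$. The map $\psi$ is defined at the generic point of every curve in
$\overline Y$. Therefore $\psi^*\Theta$ has no poles in $(\C^*)^2$, where $W$ is
finite, and has at most simple poles along the toric boundary. It follows that
$\psi^*\Theta/\Theta$ is a regular function on $\overline Y$, and so is a
constant $\kappa'$. Then $\psi^*\alpha^0_s=\kappa'\alpha_s$. Integrating over
$\gamma$ and using $\psi_*\gamma=\kappa\gamma_0$ gives $\kappa'=\kappa$, since
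the integral \eqref{eq:period} is nonzero.

\step{Step 4.} \emph{Comparing intersection numbers.}

Away from finitely many points, $\psi$ maps $\mathcal N$ to $\mathcal N_0$.
Removing these points does not affect $H^1(\mathcal N;\Z)$. So by
\eqref{eq:H1}, $\psi^*\zeta_0=q\zeta$ for some integer $q$. By
Lemma~\ref{lem:gamma}, this means that
\begin{equation}\label{eq:pair}
\kappa\,p(\beta)\cdot\gamma_0=q\,(\beta\cdot\gamma)
\quad\text{for all }\beta\in H_1(C_s;\Z).
\end{equation}
Equivalently, the transfer map of $\psi\colon C_s\to C_s^0$ takes $\gamma_0$ to
$q\gamma$. The transfer followed by $\psi_*$ is multiplication by $\deg\psi$.
Hence $\deg\psi=q\kappa$, and in particular $q>0$.

The group $p(H_1(C_s;\Z))$ is invariant and contains $\gamma_0$. By
Lemma~\ref{lem:model} it contains $H_1(C_s^0;\Z)$, so there is an integral
$\beta$ with $p(\beta)\cdot\gamma_0=1$. Then \eqref{eq:pair} shows that
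$\kappa=qr$ for a positive integer $r$. This proves the displayed formulas.

Finally, suppose that $r=1$. By \eqref{eq:pair}, $p(\beta)\cdot\gamma_0$ is an
integer for every integral $\beta$. By equivariance, so is
$p(\beta)\cdot g\gamma_0$ for every $g\in\pi_1(U)$. The classes $g\gamma_0$ span
the unimodular lattice $H_1(C^0_s;\Z)$, so $p$ is integral. Hence $\kappa=1$ and
$q=1$.
\end{proof}

\subsection{Area estimates}

Write $(x,y)=(e^{u_1+2\pi i\theta_1},e^{u_2+2\pi i\theta_2})$. Let $V_W(R)$ be
the volume of $\{|W|\le R\}\subset(\C^*)^2$ for the measure $du\,d\theta$. This
measure is a constant multiple of $|\Theta\wedge\overline\Theta|$.

\begin{lemma}\label{lem:vol}
If $0$ is interior to $\Delta(W)$, then as $R\to\infty$,
\[
V_W(R)=\area(\Pi(W))\,(\log R)^2+O(\log R).
\]
\end{lemma}

\begin{proof}
Put $h(u)=\max_{m\in\Delta(W)}m\cdot u$. For $\lambda>0$, the set
$\{h\le\lambda\}$ has area $\lambda^2\area(\Pi(W))$. Since $|W|\le Ce^{h(u)}$
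for a constant $C$, we obtain the lower bound.

For the upper bound, note that for fixed $u$ the function $e^{-h(u)}W$ is a
trigonometric polynomial in $\theta$ of bounded degree, whose largest
coefficient is bounded away from zero uniformly in $u$. Such a polynomial has
modulus at most $\varepsilon$ on a set of measure $O(\varepsilon^c)$, for a
uniform $c>0$. In one variable, this follows by factoring: on the unit circle
the modulus is at least a constant times $\prod\min(1,|z-z_i|)$, where the $z_i$
are the roots. In two variables, apply this first to the coefficient of a
suitable power of one variable, with threshold $\varepsilon^{1/2}$, and then to
that variable.

Hence the region where $h(u)\ge\log R$ contributes at most a constant times
\[
\int_{h(u)\ge\log R}e^{-c(h(u)-\log R)}\,du=O(\log R).
\]
The remaining region has volume $\area(\Pi(W))(\log R)^2$.
\end{proof}

\begin{corollary}\label{cor:area}
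With $r$ as in Proposition~\ref{prop:map}, $\area(\Pi(W))=9/(2r)$.
\end{corollary}

\begin{proof}
Changing variables by $\psi$ gives $(qr)^2\,V_W(R)=q^2r\,V_{W_0}(R)$. Now apply
Lemma~\ref{lem:vol} to both sides.
\end{proof}

\subsection{The case $r=1$}

This case is close to the known classification of polygons that give
degenerations of $\C P^2$; see \cite{HP,AK}, and see \cite{L} for an approach
through elliptic surfaces. For an edge of $\Delta(W)$, let $\ell$ be its lattice
length and $h$ its lattice distance from the origin.

\begin{lemma}\label{lem:T}
If $r=1$, then the vertices of $\Delta(W)$ are primitive, and $h$ divides $\ell$
for every edge.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:map}, $\psi$ is birational. Use it to identify the
function fields of $Y$ and $Y_0$. This identifies $W$ with $W_0$ and preserves
$\Theta$.

Given an edge, choose monomial coordinates $(\xi,\eta)$ such that the
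corresponding toric divisor is $D=\{\xi=0\}$. Then
\[
W=\xi^{-h}\bigl(f(\eta)+O(\xi)\bigr),
\]
where the Laurent polynomial $f$ has lowest and highest exponents $j$ and
$j+\ell$. The ends of the edge are $(-h,j)$ and $(-h,j+\ell)$.

The divisor $D$ appears on some iterated blowup of $Y_0$, obtained by repeatedly
blowing up its center. Since $\Theta$ has a pole along $D$, each of these
centers is a node of the polar cycle of $\Theta$. Indeed, $\Theta$ is regular
along every divisor lying over any other point. Thus $D$ is a component of a
cycle of rational curves, and this cycle is the entire fiber of $W_0$ over
$\infty$. The pole orders of $W_0$ along adjacent components are coprime. This
holds on $Y_0$, where they all equal $1$, and it is preserved by blowing up a
node.

Let $z_\pm$ be the two nodes on $D$, and let $h_\pm$ be the pole orders along
the neighboring components. The points $z_\pm$ are the poles of the residue of
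$\Theta$ on $D$, so they are the points $\eta=0$ and $\eta=\infty$. On the
blowup, write $\operatorname{div}(\xi)=D+D'$, where $D'$ does not contain $D$.
Since $f$ is the restriction of $\xi^hW_0$ to $D$,
\[
\operatorname{div}(f)=h\,D'|_D-h_+z_+-h_-z_- .
\]
So $j$ and $j+\ell$ are prime to $h$, which says that the ends of the edge are
primitive. Also, each zero of $f$ in $\C^*$ has order divisible by $h$, and
these orders add up to $\ell$.
\end{proof}

\begin{proposition}\label{prop:r1}
If $r=1$, then $\Delta(W)$ is the triangle with vertices $(1,0)$, $(0,1)$ and
$-n_k$, for some $k$.
\end{proposition}

\begin{proof}
Consider the toric surface whose fan consists of the cones over the edges of
$\Delta(W)$. By Lemma~\ref{lem:T}, an edge with $\ell=dh$ gives a point of type
$\frac1{dh^2}(1,dha-1)$ with $a$ prime to $h$. This is a T-singularity, or a
smooth point, with Milnor number $d-1$. Noether's formula for rational surfaces
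with T-singularities \cite[Proposition 2.6]{HP} states that $K^2$, the Picard
number and the Milnor numbers add up to $10$. Here the Picard number is the
number of edges minus two. So the formula reads
\[
K^2+\sum_{\text{edges}}\ell/h=12 .
\]
The anticanonical polygon is a translate of $\Pi(W)$, so $K^2=9$ by
Corollary~\ref{cor:area}. Hence $\Delta(W)$ is a triangle, and $\ell=h$ for each
of its edges.

Two of its vertices are $(1,0)$ and $(0,1)$. Write the third as $(-i,-j)$, where
$i,j>0$. The determinant of the two ends of an edge is $\pm\ell h$. So
$i=h_1^2$ and $j=h_2^2$, where $h_1,h_2$ are the distances from the origin of
the two edges through the third vertex. Now
\[
\Pi(W)=\{u\in\R^2_{\ge0}: iu_1+ju_2\le1+i+j\}
\]
has area $(1+i+j)^2/(2ij)$. Setting this equal to $9/2$ gives
\[
1+h_1^2+h_2^2=3h_1h_2 .
\]
If $h_1=h_2$, both equal $1$. If $h_1>h_2$, then replacing $h_1$ by
$3h_2-h_1=(1+h_2^2)/h_1$ gives a smaller positive solution, and similarly if
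$h_2>h_1$. By descent, $(h_1,h_2)=(g_{k+1},g_k)$ for some $k\in\Z$.
\end{proof}

\subsection{The rest of the proof}

The remaining case does occur.

\begin{example}\label{ex:cover}
Let $W=x+y-(x^{-1}-y^{-1})^2$. This is of corner type. Its periods vanish in
degrees not divisible by $3$, and $\phi_{3d}(W)$ is $(-1)^d\binom{3d}{d}$ times
the constant term of $(x/y-y/x)^{2d}$. So
$\phi_{3d}(W)=\binom{3d}{d}\binom{2d}{d}=\phi_{3d}(W_0)$. Here
$\Pi(W)=[0,\frac32]^2$, so $r=2$. \er
\end{example}

\begin{lemma}\label{lem:r2}
If $r\ge2$, then $\Delta(W)$ contains $-n_0$, $-n_1$ or $-n_{-1}$.
\end{lemma}

\begin{proof}
Put $\Delta'=-\Delta(W)$. We have
\[
6=\phi_3(W)=3(w_{20}+2w_{11}+w_{02}).
\]
If $w_{11}\ne0$, then $n_0\in\Delta'$ and we are done. Interchanging $x$ and $y$
if necessary, we may therefore assume that $w_{20}\ne0$. We will show that
$\Delta'$ contains $(1,1)$ or $(4,1)$. Suppose that it contains neither.

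Consider any $(i,j)$ with $j\ge1$ and $w_{ij}\ne0$. Since $\Delta'$ contains
$(-1,0)$, $(2,0)$ and $(i,j)$, it contains the points $(t,1)$ with
\[
t_-:=-1+\frac{i+1}{j}\ \le\ t\ \le\ 2+\frac{i-2}{j}=:t_+ .
\]
As $i+j\ge2$, we have $t_+\ge1$. Since $(1,1)\notin\Delta'$, it follows that
$t_->1$, that is, $i\ge2j$. The congruence $i+j\equiv2\pmod3$ improves this to
$i\ge2j+2$, so $t_+\ge4$. Since $(4,1)\notin\Delta'$, it follows that $t_->4$,
that is, $i+1>5j$.

Thus $1+i+j-6j>0$ whenever $w_{ij}\ne0$, and so $(0,6)\in\Pi(W)$. The convex set
$\Pi(W)$ also contains $(0,0)$ and $(1,1)$, so its area is at least $3$. But by
Corollary~\ref{cor:area} its area is at most $9/4$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:newton}]
By Lemma~\ref{lem:interior} we may assume that $W$ is normalized. Let $r$ be as
in Proposition~\ref{prop:map}. Apply Proposition~\ref{prop:r1} if $r=1$, and
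Lemma~\ref{lem:r2} if $r\ge2$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:obs}.

\end{document}
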